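\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cS}{\mathcal{S}}

\title{Uniqueness for the evolution $p$-Laplace equation\\ with measure initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}: We show that a nonnegative solution of $u_t=\Delta_pu$ in $\R^n\times(0,T)$ is determined by its initial trace, which may be any Radon measure. This holds for $p>\frac{2n}{n+1}$, $p\neq2$, and supplies the uniqueness statement missing from the theory of DiBenedetto and Herrero. The main step is a local B\^ocher type theorem: for two solutions of arbitrary sign, bounded in $L^1_{\rm loc}$, the trace of their maximum is the maximum of their traces. A comparison principle for signed measures follows. We also prove uniqueness for the porous medium equation with a finite signed measure as initial datum.

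\noindent{\bf Keywords}: $p$-Laplacian, initial trace, uniqueness, B\^ocher theorem, Kato inequality, comparison principle.

\noindent{\bf MSC}: 35K92, 35A02, 35R06, 35B51.

\section{Introduction}

Positive temperatures are described by a classical theorem of Widder \cite{W}.

\smallskip
\noindent{\bf Widder theorem}: {\em If $u\geq0$ solves the heat equation in $\R\times(0,T)$, then $u(\cdot,t)$ converges to a Radon measure as $t\to0$, and this measure determines $u$.}
\smallskip

For the porous medium equation, Aronson-Caffarelli \cite{AC} found the initial trace and B\'enilan-Crandall-Pierre \cite{BCP} proved existence. Uniqueness of nonnegative solutions is due to Pierre \cite{P} and Dahlberg-Kenig \cite{DK}. Their duality arguments depend on the linearity of the Laplacian. They have no counterpart for the other basic model of nonlinear diffusion,
\begin{equation}\label{eq}
u_t=\Delta_pu:=\dv A(\nabla u),\qquad A(\xi)=|\xi|^{p-2}\xi .
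\end{equation}
We always assume $n\geq1$, $0<T<\infty$, $p\neq2$ and
\[
\beta:=n(p-2)+p>0,\qquad\text{that is,}\qquad p>\tfrac{2n}{n+1}.
\]
This is the range in which the Barenblatt source solutions exist. A {\em solution} in $\Omega\times(0,T)$ is a function in $C((0,T);L^2_{\rm loc}(\Omega))\cap L^p_{\rm loc}((0,T);W^{1,p}_{\rm loc}(\Omega))$ that satisfies \eqref{eq} in $\mathcal D'$. Let $\cS(\Omega,T)$ be the set of solutions such that
\[
\sup_{0<t<T}\int_K|u(x,t)|\,dx<\infty\quad\text{for every compact }K\subset\Omega .
\]
We write $\rightharpoonup$ for convergence against functions in $C_c(\Omega)$. If $u(\cdot,t)\rightharpoonup\mu_u$ as $t\to0$, then $\mu_u$ is the {\em trace} of $u$.

DiBenedetto-Herrero \cite{DH1,DH2} (see also \cite{D}) proved the following.

\begin{theorem}\label{tDH}
Let $u\geq0$ be a solution in $\R^n\times(0,T_0)$ and let $T<T_0$. Then $u\in\cS(\R^n,T)$ and $u$ has a trace. If $p>2$, then also
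\begin{equation}\label{growth}
\sup_{0<t<T}\ \sup_{R\geq1}\ R^{-\frac{\beta}{p-2}}\int_{B_R}|u(x,t)|\,dx<\infty .
\end{equation}
\end{theorem}

They also constructed a solution for every nonnegative Radon measure, subject to the matching growth condition when $p>2$. Their uniqueness theorems, however, need convergence in $L^1_{\rm loc}$ as $t\to0$, and so they do not decide whether a singular trace determines the solution. Kamin-V\'azquez \cite{KV} settled the case of a Dirac mass for $p>2$. For general measures the question has, to our knowledge, remained open. We answer it by means of the following local result.

\begin{theorem}[B\^ocher theorem at the initial time]\label{tB}
Let $\Omega\subset\R^n$ be open and $u,v\in\cS(\Omega,T)$. Then the traces $\mu_u,\mu_v$ exist, and
\begin{equation}\label{main}
(u-v)^+(\cdot,t)\rightharpoonup(\mu_u-\mu_v)^+\quad\text{as }t\to0 .
\end{equation}
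Moreover, $w=\max\{u,v\}$, extended by zero to $t\leq0$, satisfies
\begin{equation}\label{bocher}
w_t-\Delta_pw=-\kappa+\max\{\mu_u,\mu_v\}\otimes\delta_0(t)\quad\text{in }\mathcal D'(\Omega\times(-\infty,T)),
\end{equation}
where $\kappa$ is a nonnegative Radon measure concentrated on $\{t>0\}$.
\end{theorem}

In particular, if two solutions have the same trace, their difference tends to zero strongly in $L^1_{\rm loc}$. This leads to comparison and uniqueness.

\begin{theorem}[Comparison principle]\label{tC}
Let $u,v\in\cS(\R^n,T)$. If $p>2$, assume that both satisfy \eqref{growth}. If $\mu_u\leq\mu_v$, then $u\leq v$. In particular, $\mu_u=\mu_v$ implies $u=v$.
\end{theorem}

\begin{theorem}[Widder theorem for the $p$-Laplacian]\label{tW}
Two nonnegative solutions of \eqref{eq} in $\R^n\times(0,T)$ with the same trace coincide.
\end{theorem}

The idea behind \eqref{main} also removes the sign condition from Pierre's theorem. We do not know an earlier proof of this in dimension $n\geq2$.

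\begin{theorem}\label{tP}
Let $m>1$. Let $u,v\in C((0,T);L^1(\R^n))\cap L^\infty(0,T;L^1(\R^n))$ be bounded on $\R^n\times(\tau,T)$ for every $\tau>0$, and satisfy $u_t=\Delta(|u|^{m-1}u)$ in $\mathcal D'$. Then $u$ and $v$ have traces. If the traces are equal, then $u=v$.
\end{theorem}

Our starting point is the distributional method of Li-Liu-Wu-Xu \cite{LLWX} for isolated singularities, which goes back to Br\'ezis-Lions \cite{BL} and Kato \cite{K}. It has three parts. The maximum of two subsolutions is a subsolution. A distribution with a sign is a measure, and cutoff functions show that this measure stays finite near the singular set. Finally, one identifies the part carried by the singular set.

Here the singular set is $\{t=0\}$, and the measure is the defect $\kappa$ of $\max\{u,v\}$. Since $\kappa$ is finite and does not charge $\{t=0\}$, it disappears when we blow up at a typical point of the trace. We are then left with two entire solutions whose maximum is again a solution. We would like to conclude that they are ordered, but no strong comparison principle is available for this purpose. For $p>2$ we apply the same reasoning to all members of the family
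\begin{equation}\label{family}
u_\lambda(x,t)=\lambda u(x,\lambda^{p-2}t),\qquad\lambda>0,
\end{equation}
and use the following rigidity theorem.

\begin{theorem}\label{tR}
Let $p>2$ and let $u,v$ be solutions in $\R^n\times(0,\infty)$. Suppose that $\max\{u,0\}$, $\max\{v,0\}$ and $\max\{u_\lambda,v\}$, for every $\lambda>0$, are solutions. Then $u\leq v$ everywhere or $u\geq v$ everywhere.
\end{theorem}

For $p<2$ its place is taken by a logarithmic estimate in which the cutoff is a function of the solutions themselves. Other tools are borrowed. The family \eqref{family} was exploited by B\'enilan-Crandall \cite{BC}, logarithmic test functions are due to Moser \cite{Mo}, and the blow-up uses tangent measures in the sense of Preiss \cite{Pr}. The passage from $L^1_{\rm loc}$ convergence to uniqueness follows \cite{DH1,DH2}.

For a pair of solutions $u,v$ we write
\[
z=u-v,\qquad F=A(\nabla u)-A(\nabla v),\qquad D=F\cdot\nabla z,\qquad S=|\nabla u|+|\nabla v| .
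\]
The standard vector inequalities give
\begin{equation}\label{vec}
D\geq cS^{p-2}|\nabla z|^2,\qquad |F|\leq CS^{p-2}|\nabla z|,
\end{equation}
where all terms are read as zero if $S=0$. Fix a smooth convex function $P$ with $P=0$ on $(-\infty,0]$ and $P'=1$ on $[1,\infty)$. The functions $P_\iota(s)=\iota P(s/\iota)$ approximate $s^+$ as $\iota\to0$. For $h,r>0$, the equation is invariant under
\begin{equation}\label{scale}
u\mapsto h^{-1}u(x_0+rx,\ r^ph^{2-p}t).
\end{equation}
This scaling divides traces and defect measures by $hr^n$.

Section \ref{s2} proves Theorem \ref{tB}, and Section \ref{s3} proves Theorems \ref{tC}--\ref{tP}. The local estimates are collected in Section \ref{s4}. The lemmas on the maximum of two solutions, together with Theorem \ref{tR}, are proved in Section \ref{s5}. The last two sections do not depend on Sections \ref{s2} and \ref{s3}.

\section{B\^ocher type theorem}\label{s2}

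\begin{proof}[Proof of Theorem \ref{tB}]
Lemmas \ref{lKato} and \ref{lfin} provide the defect measure $\kappa[u,v]$ of $\max\{u,v\}$ and the trace $\sigma[u,v]$ of $(u-v)^+$. Thus $\mu_u=\sigma[u,0]-\sigma[0,u]$ exists, and so does $\mu_v$. Put $\sigma^+=\sigma[u,v]$ and $\sigma^-=\sigma[v,u]$, so that $\sigma^+-\sigma^-=\mu_u-\mu_v$. By \eqref{id0}, equation \eqref{bocher} holds with $\mu_v+\sigma^+$ in place of $\max\{\mu_u,\mu_v\}$. Hence both assertions follow once we show that $\sigma^+$ and $\sigma^-$ are mutually singular.

Let $\omega$ be the trace of $|u|+|v|$. Then $\sigma^\pm=f^\pm\omega$ with $0\leq f^\pm\leq1$. Fix a closed ball $K\subset\Omega$. We prove in five steps that $f^+f^-=0$ $\omega$-a.e.\ in the interior of $K$.

\smallskip
\textit{Step 1.} We choose a point and a sequence of scales.

Suppose first that $p<2$. For $j\geq3$ we apply Lemma \ref{llog} with $N=j$. Choose $\delta_j<1/j$ so small that $\ell_j=\log(1/\delta_j)$ satisfies $C_j/\ell_j\leq4^{-j}$. Let $s_j\in(0,1]$ be the time given by the lemma, and put $G_j(s)=\log(1+s^+/\delta_j)$. For $h>0$ and Borel sets $E\subset K$, define
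\[
\Gamma_{j,h}(E)=\frac{h}{\ell_j^2}\int_0^{s_j}\!\!\int_E\chi_{\{h/j\leq|u|+|v|\leq jh\}}\,S^{p-2}\,|\nabla G_j(z/h)|^2\,dx\,dt .
\]
Then $\Gamma_{j,h}(K)\leq4^{-j}$ for every $h$. If $p>2$, simply put $s_j=1$ and $\Gamma_{j,h}=0$. In both cases let
\[
H_j=(j/s_j)^{n/\beta},\qquad\Gamma=\sum_{j\geq3}2^j(\Gamma_{j,1}+\Gamma_{j,H_j}).
\]
The measure $\Gamma$ is finite.

Let $\mathcal K$ be the countable family formed by $\kappa[u,0]$, $\kappa[v,0]$ and $\kappa[u_\lambda,v]$ with $\lambda>0$ rational. By the Besicovitch differentiation theorem \cite[Chapter 2]{Ma}, $\omega$-a.e.\ interior point $x_0$ of $K$ has the following properties. All balls are centred at $x_0$.
\begin{itemize}
\item[(a)] $\omega(B_r)/r^n\to d\in(0,\infty]$ as $r\to0$.
\item[(b)] $x_0$ is a Lebesgue point of $f^+$ and $f^-$ with respect to $\omega$.
\item[(c)] $\limsup_{r\to0}\Gamma(B_r)/\omega(B_r)<\infty$.
\item[(d)] For every $\kappa\in\mathcal K$,
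\[
\lim_{i\to\infty}\ \lim_{r\to0}\ \frac{\kappa(B_r\times(0,1/i))}{\omega(B_r)}=0 .
\]
\end{itemize}
To check (d), let $g_i(x_0)$ be the inner limit. The functions $g_i$ decrease, and $\int_Kg_i\,d\omega\leq\kappa(K\times(0,1/i))$. The right side tends to zero because $\kappa$ is finite up to $t=0$, by Lemma \ref{lfin}.

Fix such a point $x_0$, and fix $R_0$ with $B_{R_0}\subset K$. From now on constants may depend on $x_0$. If $d<\infty$, take $h_j=1$ and $r_j=(s_j/j)^{1/p}$. If $d=\infty$, take $h_j=H_j$ and let $r_j$ be the largest $r\leq R_0$ with $\omega(B_r)\geq h_jr^n$. In the second case $h_jr_j^n\leq\omega(K)$. So in both cases $h_j\geq1$, $r_j\to0$, and for large $j$
\begin{equation}\label{doubling}
\omega(B_{r_j})\geq c\,h_jr_j^n,\qquad\omega(B_\rho)\leq C_*h_j\rho^n\quad\text{for }r_j\leq\rho\leq R_0 .
\end{equation}
The corresponding time scale is $t_j=r_j^ph_j^{2-p}=(h_jr_j^n)^{p/n}h_j^{-\beta/n}$. In both cases
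\begin{equation}\label{tj}
t_j\leq Cs_j/j .
\end{equation}
Define
\[
u_j(x,t)=h_j^{-1}u(x_0+r_jx,t_jt),\qquad v_j(x,t)=h_j^{-1}v(x_0+r_jx,t_jt),\qquad z_j=u_j-v_j .
\]

\smallskip
\textit{Step 2.} We show that for all $R,\Theta>0$,
\begin{equation}\label{mass}
\limsup_{j\to\infty}\ \sup_{0<t<\Theta}\ \int_{B_R(0)}(|u_j|+|v_j|)\,dx<\infty .
\end{equation}

Write $h=h_j$ and $\tau(\rho)=\min\{T,\tau_0\rho^ph^{2-p}\}$. We claim that there are $C_0$ and $\tau_0\in(0,1]$, independent of $j$, such that for each $\rho=4^{-i}R_0\geq r_j$, $i\geq0$,
\begin{equation}\label{ind}
\int_{B_\rho(x_0)}(|u|+|v|)(x,t)\,dx\leq C_0h\rho^n\quad\text{for }0<t<\tau(\rho).
\end{equation}
Since $h\geq1$, we can fix $C_0\geq2^nC_*+1$ so that \eqref{ind} holds for $\rho=R_0$.

Assume that it holds for $4\rho$, and rescale by \eqref{scale} with $r=\rho$. The interval $(0,\tau(\rho))$ becomes an interval of length at most $\tau_0$, on which the rescaled solutions have mass at most $4^nC_0$ in $B_4(0)$. Use \eqref{id0} for the pairs $(u,0)$, $(0,u)$, $(v,0)$, $(0,v)$, with a cutoff $0\leq\varphi\leq1$ supported in $B_2(0)$ and equal to $1$ on $B_1(0)$. By \eqref{doubling} and Lemma \ref{lest}, the rescaled mass in $B_1(0)$ is at most
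\[
2^nC_*+C(n,p,C_0)\,\tau_0^{\epsilon}.
\]
We fix $\tau_0$ so that the last term is at most $1$. This proves \eqref{ind} by induction.

Given $R$ and $\Theta$, choose $R'\geq\max\{R,1\}$ with $\tau_0(R')^p>\Theta$. For large $j$ there is an admissible $\rho\in[R'r_j,4R'r_j]$, and $\tau(\rho)>\Theta t_j$ because $t_j\to0$. Now \eqref{mass} follows from \eqref{ind}.

\smallskip
\textit{Step 3.} We pass to the limit.

By \eqref{mass} and (R1) of Section \ref{s4}, a subsequence of $(u_j,v_j)$ converges to a pair of solutions $(\bar u,\bar v)$ in $\R^n\times(0,\infty)$. The convergence is locally uniform, and so is that of the spatial gradients. Put $\bar z=\bar u-\bar v$.

By \eqref{doubling}, we may assume that the rescaled measures $\omega_j$ converge to a Radon measure $\bar\omega\neq0$. By (b) and \eqref{doubling}, the rescaled measures $\sigma_j^\pm$ converge to $f^\pm(x_0)\bar\omega$. By (d), \eqref{doubling} and $t_j\to0$, the rescaled version of each $\kappa\in\mathcal K$ has mass tending to zero on every set $B_R(0)\times(0,\Theta)$.

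The scalings \eqref{family} and \eqref{scale} commute. The stability statement in Lemma \ref{lKato} therefore gives
\begin{equation}\label{zero}
\kappa[\bar u,0]=\kappa[\bar v,0]=\kappa[\bar u_\lambda,\bar v]=0
\end{equation}
for rational $\lambda>0$. A second application extends this to all $\lambda>0$.

Let $\varphi\in C_0^\infty(\R^n)$. By \eqref{id0}, \eqref{mass} and Lemma \ref{lest}, for small $t$ we have
\[
\Big|\int z_j^\pm(x,t)\varphi\,dx-\int\varphi\,d\sigma_j^\pm\Big|\leq C_\varphi t^\epsilon+o(1)\quad\text{as }j\to\infty .
\]
Consequently
\begin{equation}\label{limtrace}
\lim_{t\to0}\int\bar z^\pm(x,t)\varphi\,dx=f^\pm(x_0)\int\varphi\,d\bar\omega .
\end{equation}
If both $f^+(x_0)$ and $f^-(x_0)$ were positive, then $\bar z(\cdot,t)$ would take both signs for small $t$. The last two steps exclude this.

\smallskip
\textit{Step 4.} Let $p>2$. By \eqref{zero}, Theorem \ref{tR} applies to $\bar u$ and $\bar v$. Hence $\bar z$ has one sign.

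\smallskip
\textit{Step 5.} Let $p<2$, and suppose that $\bar z(x_1,t_0)>0>\bar z(x_2,t_0)$.

By \eqref{zero} and Lemma \ref{lKato}, the four functions $\bar u^\pm,\bar v^\pm$ are nonnegative solutions. One of them does not vanish identically at time $t_0$. By (R3) it is then positive on $\R^n\times\{t_0\}$.

Choose a ball $B=B_R(0)$ containing $x_1$ and $x_2$, and a sufficiently short interval $J$ around $t_0$. For large $j$, on $B\times J$ we have
\[
1/j\leq|u_j|+|v_j|\leq j,\qquad|\nabla u_j|+|\nabla v_j|\leq C .
\]
Also, for $t\in J$, we have $z_j\geq c>0$ on a fixed ball around $x_1$ and $z_j<0$ on a fixed ball around $x_2$. So $G_j(z_j)\geq\ell_j/2$ on the first ball and $G_j(z_j)=0$ on the second. The Poincar\'e inequality gives
\[
\int_J\int_B|\nabla G_j(z_j)|^2\geq c\,\ell_j^2 .
\]
On the other hand, $t_jJ\subset(0,s_j)$ for large $j$, by \eqref{tj}. Since $p<2$, the gradient bound is a lower bound for the weight $S^{p-2}$ after rescaling. Scaling back and using (c) and \eqref{doubling}, we obtain
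\[
\int_J\int_B|\nabla G_j(z_j)|^2\leq C\ell_j^2\,\frac{\Gamma_{j,h_j}(B_{Rr_j}(x_0))}{h_jr_j^n}\leq C2^{-j}\ell_j^2 .
\]
The two estimates are incompatible for large $j$.

Thus $f^+(x_0)f^-(x_0)=0$ in both cases, and the theorem is proved.
\end{proof}

\section{Comparison principles and uniqueness}\label{s3}

\subsection{Proof of Theorem \ref{tC}}

\begin{proof}
Using \eqref{family}, we may assume $T=1$. Theorem \ref{tB} gives $\sigma[u,v]=0$. By \eqref{id0} and Lemma \ref{lest}, for every $R$ and all small $t$,
\[
\int_{B_R}z^+(x,t)\,dx\leq C_Rt^\epsilon,\qquad\sup_{B_R}z^+(\cdot,t)\leq C_Rt^{-n/\beta}.
\]
Fix $q>1$ with $n(q-1)<\beta\epsilon$. Then
\begin{equation}\label{Lq}
\int_{B_R}(z^+)^q(x,t)\,dx\leq C_R\,t^{\epsilon-n(q-1)/\beta}\to0\quad\text{as }t\to0 .
\end{equation}
Let $\Phi=(P_\iota+\iota)^q$, which satisfies $\Phi''\geq q(q-1)(P_\iota+\iota)^{q-2}(P_\iota')^2$. For a weight $\phi\geq0$ put $E(t)=\int\Phi(z)\phi\,dx$. The chain rule \eqref{chain} gives
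\begin{equation}\label{E}
E'=-\int\Phi''(z)D\,\phi-\int\Phi'(z)F\cdot\nabla\phi .
\end{equation}

\textit{Case 1: $p>2$.} For $R\geq1$, the solutions $R^{-p/(p-2)}u(Rx,t)$ have uniformly bounded mass in $B_4$, by \eqref{growth}. The same is true for $v$. Lemma \ref{lest} then shows that the estimates above hold for all $t<1$, with $C_R$ of polynomial growth. Since $(n+1)(p-2)=\beta-2$, it also gives
\[
S^{p-2}\leq C(1+|x|^2)\,t^{\frac2\beta-1}.
\]
Take $\phi=(1+|x|^2)^{-b}$ with $b$ large. This weight is allowed in \eqref{E}, because $u$, $v$ and their gradients grow polynomially. We have $|F|^2\leq CS^{p-2}D$ by \eqref{vec}, and $(\Phi')^2\leq C\Phi\Phi''$. Hence
\[
E'\leq C\int S^{p-2}\,\Phi(z)\frac{|\nabla\phi|^2}{\phi}\leq Ct^{\frac2\beta-1}E .
\]
The factor $t^{2/\beta-1}$ is integrable at zero. Gronwall's inequality and the limit $\iota\to0$ give
\[
\int(z^+)^q(x,t)\phi\,dx\leq C\int(z^+)^q(x,s)\phi\,dx\qquad(0<s<t<1).
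\]
The right side tends to zero with $s$, by \eqref{Lq}. So $z^+=0$.

\textit{Case 2: $p<2$.} Now \eqref{vec} and $|\nabla z|\leq S$ imply $|F|^{p/(p-1)}\leq CD$. Put $a=(2-p)/q\in(0,1)$. Where $\Phi'\neq0$ we have $(\Phi')^p(\Phi'')^{1-p}\leq C\Phi^{1-a}$.

Take $\phi=\eta(x/R)^{p/a}$, where $\eta\in C_0^\infty(B_2)$, $0\leq\eta\leq1$ and $\eta=1$ on $B_1$. Then $|\nabla\phi|^p\phi^{1-p}\leq CR^{-p}\phi^{1-a}$. Young's and H\"older's inequalities turn \eqref{E} into
\[
E'\leq CR^{-p}\int(\Phi(z)\phi)^{1-a}\leq CR^{na-p}E^{1-a}.
\]
Integrate over $(s,t)$, let $\iota\to0$, and then let $s\to0$ using \eqref{Lq}. We find
\[
\Big(\int_{B_R}(z^+)^q(x,t)\,dx\Big)^a\leq Ct\,R^{na-p}.
\]
Since $na<n(2-p)<p$, letting $R\to\infty$ gives $z^+=0$.
\end{proof}

\subsection{Proof of Theorem \ref{tW}}

\begin{proof}
By Theorem \ref{tDH}, both solutions satisfy the hypotheses of Theorem \ref{tC} on $(0,T')$ for every $T'<T$.
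\end{proof}

\subsection{Proof of Theorem \ref{tP}}

\begin{proof}
We use two known facts about the class of solutions in the statement.

First, the equation generates an odd, order preserving, integral preserving contraction semigroup $Q_t$ on $L^1(\R^n)$. Its orbits belong to the class, and each solution in the class satisfies $u(t)=Q_{t-\tau}u(\tau)$ for $0<\tau<t$. See \cite{BrC} and \cite[Chapter 9]{V}.

Second, each nonnegative solution in the class has a trace $\nu$, which is a finite measure and determines the solution. This solution, denoted by $Q_t\nu$, exists for every finite $\nu\geq0$. It has integral $\nu(\R^n)$ and is nondecreasing in $\nu$. See \cite{AC,BCP,P,DK} and \cite[Chapter 13]{V}.

Order preservation gives Kato's inequality in the form $u^\pm(t)\leq Q_{t-\tau}u^\pm(\tau)$. It follows that $Q_{t-\tau}u^\pm(\tau)$ increases as $\tau\downarrow0$, and that $\|u^\pm(\tau)\|_1$ increases to a finite limit $M_\pm$. Hence $Q_{t-\tau}u^\pm(\tau)$ converges in $L^1$ to a nonnegative solution $w_\pm(t)\geq u^\pm(t)$ with integral $M_\pm$. In particular,
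\begin{equation}\label{pme}
\|w_\pm(t)-u^\pm(t)\|_1=M_\pm-\|u^\pm(t)\|_1\to0\quad\text{as }t\to0 .
\end{equation}
Write $w_\pm(t)=Q_t\nu_\pm$. Then $u$ has the trace $\mu=\nu_+-\nu_-$. Put $\nu=\min\{\nu_+,\nu_-\}$. Since $\min\{u^+,u^-\}=0$, \eqref{pme} gives
\[
\nu(\R^n)=\int Q_t\nu\,dx\leq\int\min\{w_+,w_-\}(t)\,dx\to0 .
\]
Thus $\nu_\pm=\mu^\pm$, and $u(t)-Q_t\mu^++Q_t\mu^-\to0$ in $L^1$. If $v$ has the same trace, it follows that $\|u(t)-v(t)\|_1\to0$. The contraction property yields $u=v$.
\end{proof}

\section{Regularity of solutions}\label{s4}

We quote three standard facts about \eqref{eq}.
\begin{itemize}
\item[(R1)] Solutions and their spatial gradients are locally H\"older continuous in $(x,t)$. If $u$ is a solution in $B_1\times(0,1)$ and $\sup_t\int_{B_1}|u|\,dx\leq M$, then the H\"older norms of $u$ and $\nabla u$ in $B_{1/2}\times(\frac12,1)$ are bounded in terms of $n,p,M$. See \cite[Chapters III--V, VIII, IX]{D} and \cite{DF}. The bound on $\sup|u|$ uses $\beta>0$.
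\item[(R2)] If $p>2$, then for every $c>0$ the Barenblatt function
\[
\mathcal B_c(x,t)=t^{-\frac n\beta}\Big(c-\gamma_p\big(|x|t^{-\frac1\beta}\big)^{\frac p{p-1}}\Big)_+^{\frac{p-1}{p-2}},\qquad\gamma_p=\tfrac{p-2}{p}\beta^{-\frac1{p-1}},
\]
is a solution in $\R^n\times(0,\infty)$.
\item[(R3)] If $\frac{2n}{n+1}<p<2$ and $u\geq0$ is a solution in $\R^n\times(0,\infty)$, then for each $t$ the function $u(\cdot,t)$ is either everywhere positive or identically zero. This follows from the elliptic form of the Harnack inequality \cite{DGV}.
\end{itemize}

Let $u,v$ be solutions and $\Phi\in C^2(\R^2)$. Mollify both equations in $x$, apply the usual chain rule, and remove the mollification using (R1). This gives, in $\mathcal D'$,
\begin{equation}\label{chain}
\partial_t\Phi(u,v)=\dv\big(\Phi_uA(\nabla u)+\Phi_vA(\nabla v)\big)-A(\nabla u)\cdot\nabla\Phi_u-A(\nabla v)\cdot\nabla\Phi_v .
\end{equation}
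For a function of $z$ alone, it reads $\partial_t\Phi(z)=\dv(\Phi'(z)F)-\Phi''(z)D$.

\begin{lemma}\label{lest}
Let $u$ be a solution in $B_4\times(0,T)$ with $T\leq1$ and $\sup_t\int_{B_4}|u|\,dx\leq M$. There are $\epsilon=\epsilon(n,p)>0$ and $C=C(n,p,M)$ such that for $0<t<T$,
\[
\sup_{B_3}|u(\cdot,t)|\leq Ct^{-\frac n\beta},\qquad\sup_{B_3}|\nabla u(\cdot,t)|\leq Ct^{-\frac{n+1}\beta},\qquad\int_0^t\!\!\int_{B_2}|\nabla u|^{p-1}\leq Ct^\epsilon .
\]
\end{lemma}

\begin{proof}
Let $x_0\in B_3$, $0<t_0<T$ and $\rho=t_0^{1/\beta}$. The solution $\rho^nu(x_0+\rho x,t_0t)$ has mass at most $M$ in $B_1$. So (R1) gives the first two estimates.

For the third, let $2s\leq t$, $H=s^{-n/\beta}$ and $k=(p-2)^+$. Note that $H\geq1$ and $sH^k=s^{\min\{1,p/\beta\}}\leq1$. Let $0<\gamma<1$, and define $\Phi$ by $\Phi(0)=\Phi'(0)=0$ and $\Phi''(y)=(1+|y|)^{\gamma-1}$. Test \eqref{chain} for $\Phi(u)$ with $\eta^p$, where $\eta\in C_0^\infty(B_3)$, $0\leq\eta\leq1$ and $\eta=1$ on $B_2$. By Young's inequality and the first estimate,
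\begin{align*}
\int_s^{2s}\!\!\int_{B_2}|\nabla u|^p(1+|u|)^{\gamma-1}
&\leq C\int_{B_3}(1+|u(x,s)|)^{1+\gamma}dx+C\int_s^{2s}\!\!\int_{B_3}(1+|u|)^{\gamma+p-1}\\
&\leq CH^\gamma+CsH^{\gamma+k}\leq CH^\gamma .
\end{align*}
H\"older's inequality now gives
\[
\int_s^{2s}\!\!\int_{B_2}|\nabla u|^{p-1}\leq CH^{\frac{\gamma(p-1)}p}\Big(\int_s^{2s}\!\!\int_{B_2}(1+|u|)^{(1-\gamma)(p-1)}\Big)^{\frac1p}\leq CH^{\frac{\gamma(p-1)}p}(sH^k)^{\frac1p}.
\]
For small $\gamma=\gamma(n,p)$, the right side is a constant times a positive power of $s$. Summing over $s=2^{-i}t$, $i\geq1$, finishes the proof.
\end{proof}

By scaling and covering, every $u\in\cS(\Omega,T)$ satisfies the corresponding estimates on compact subsets of $\Omega$ for small $t$. In particular,
\begin{equation}\label{flux}
|\nabla u|^{p-1}\in L^1(K\times(0,t))\quad\text{for compact }K\subset\Omega\text{ and }t<T .
\end{equation}

\section{The maximum of two solutions}\label{s5}

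\subsection{Statements of the lemmas}

\begin{lemma}[Kato inequality]\label{lKato}
Let $u,v$ be solutions in $\Omega\times(0,T)$. Then
\[
\kappa[u,v]:=-(\partial_t-\Delta_p)\max\{u,v\}
\]
is a nonnegative Radon measure on $\Omega\times(0,T)$, and $\kappa[u,v]=\kappa[v,u]=\kappa[-u,-v]$. For $\varphi\in C_0^\infty(\Omega)$ and $0<s<t<T$,
\begin{equation}\label{id}
\int z^+(x,t)\varphi\,dx+\int_{\Omega\times(s,t)}\varphi\,d\kappa[u,v]=\int z^+(x,s)\varphi\,dx-\int_s^t\!\!\int_{\{z>0\}}F\cdot\nabla\varphi .
\end{equation}
If solutions $u_j,v_j$ converge to $u,v$ locally uniformly together with their spatial gradients, then $\kappa[u_j,v_j]\to\kappa[u,v]$ in $\mathcal D'$.
\end{lemma}

\begin{lemma}\label{lfin}
Let $u,v\in\cS(\Omega,T)$. Then $\kappa[u,v](K\times(0,t))<\infty$ for compact $K\subset\Omega$ and $t<T$. Moreover, $z^+$ has a trace $\sigma[u,v]\geq0$, and for $\varphi\in C_0^\infty(\Omega)$,
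\begin{equation}\label{id0}
\int z^+(x,t)\varphi\,dx+\int_{\Omega\times(0,t)}\varphi\,d\kappa[u,v]=\int\varphi\,d\sigma[u,v]-\int_0^t\!\!\int_{\{z>0\}}F\cdot\nabla\varphi .
\end{equation}
\end{lemma}

\begin{lemma}\label{lsign}
Let $p>2$, and let $u,v$ be solutions in $\R^n\times(0,\infty)$ with $\kappa[u,v]=0$. Then $\nabla z=0$ at every zero of $z$. For each $x$, the function $t\mapsto z(x,t)$ does not take both signs.
\end{lemma}

\begin{lemma}\label{llog}
Let $p<2$ and $u,v\in\cS(\Omega,T)$. Let $K\subset\Omega$ be compact and $N\geq2$. There is a constant $C_N$ with the following property. For every $\delta\in(0,\frac13)$ there is $s\in(0,\min\{1,T\})$ such that $G(y)=\log(1+y^+/\delta)$ satisfies
\[
h\int_0^s\!\!\int_K\chi_{\{h/N\leq|u|+|v|\leq Nh\}}\,S^{p-2}\,|\nabla G(z/h)|^2\leq C_N\log\frac1\delta\quad\text{for all }h>0 .
\]
\end{lemma}

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{lKato}]
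Put $w=\max\{u,v\}=v+z^+$. Almost everywhere, $A(\nabla w)=A(\nabla v)+F\chi_{\{z>0\}}$. Hence
\[
\kappa[u,v]=\dv(F\chi_{\{z>0\}})-\partial_tz^+ .
\]
By \eqref{chain}, this is the limit in $\mathcal D'$ of the nonnegative functions $P_\iota''(z)D$. So it is a nonnegative Radon measure. Testing with $\varphi$ times cutoffs increasing to $\chi_{(s,t)}$ gives \eqref{id}. Comparing \eqref{id} with the integrated form of \eqref{chain}, we also obtain
\begin{equation}\label{approx}
\lim_{\iota\to0}\int_s^t\!\!\int P_\iota''(z)D\,\varphi=\int_{\Omega\times(s,t)}\varphi\,d\kappa[u,v].
\end{equation}

Next, $\min\{u,v\}=u+v-w$, and its flux is $A(\nabla u)+A(\nabla v)-A(\nabla w)$. Thus $(\partial_t-\Delta_p)\min\{u,v\}=\kappa[u,v]$. Since the operator is odd, the symmetries follow.

For stability, note that $F=0$ a.e.\ on $\{z=0\}$. Therefore $F_j\chi_{\{z_j>0\}}\to F\chi_{\{z>0\}}$ a.e., and the convergence is locally bounded.
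\end{proof}

\begin{proof}[Proof of Lemma \ref{lfin}]
Take $\varphi\geq0$ in \eqref{id}. By \eqref{flux} and the definition of $\cS$, the right side stays bounded as $s\to0$. This proves that $\kappa[u,v]$ is finite up to $t=0$. It then follows from \eqref{id} that $\int z^+(x,s)\varphi\,dx$ converges for every $\varphi\in C_0^\infty(\Omega)$. The limit is a nonnegative Radon measure, and the mass bound extends the convergence to $C_c(\Omega)$. Letting $s\to0$ in \eqref{id} gives \eqref{id0}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lsign}]
Since $w=\max\{u,v\}$ is a solution, (R1) shows that $z^+=w-v$ and $z^-=w-u$ are $C^1$ in $x$. Both are nonnegative, so their gradients vanish at the zeros of $z$. This is the first assertion.

Suppose that $z(x_0,t_1)>0>z(x_0,t_2)$. Exchanging $u$ and $v$ if necessary, we may assume $t_1<t_2$. Choose a smooth $\eta\not\equiv0$, supported in a small ball on which $z(\cdot,t_1)\geq c_0>0$ and $z(\cdot,t_2)<0$.

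Let $F_+$ and $D_+$ be the quantities $F$ and $D$ for the pair of solutions $(w,v)$. Since $p>2$ and the gradients are locally bounded, \eqref{vec} gives $|F_+|^2\leq CD_+$ on $\operatorname{supp}\eta\times[t_1,t_2]$. By \eqref{chain}, for $\delta>0$ and $t_1\leq t\leq t_2$,
\[
\frac d{dt}\int\log(z^++\delta)\,\eta^2=\int\frac{D_+\eta^2}{(z^++\delta)^2}-2\int\frac{\eta\,F_+\cdot\nabla\eta}{z^++\delta}\geq-C,
\]
with $C$ independent of $\delta$. Hence $(\log\delta-\log c_0)\int\eta^2\geq-C(t_2-t_1)$. This is false for small $\delta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{llog}]
Choose $\eta\in C_0^\infty(\Omega)$ with $0\leq\eta\leq1$ and $\eta=1$ on $K$, and let $K'=\operatorname{supp}\eta$. Constants below may depend on $u,v,\eta,N$, but not on $h$, $\delta$ or $\iota$. Put $\ell=\log(1/\delta)>1$.

\textit{Step 1.} For $k>0$, apply \eqref{chain} to the function of $u$ with $\Phi(0)=0$ and $\Phi'(y)=k\arctan(y/k)$. We have $0\leq\Phi(y)\leq2k|y|$ and $|\Phi'|\leq2k$, and $\Phi''\geq\frac12$ on $[-k,k]$. Test with $\eta$, and use the mass bound and \eqref{flux}. Doing the same for $v$, we get
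\begin{equation}\label{level}
\int_0^{T/2}\!\!\int S^p\chi_{\{|u|\leq k,\ |v|\leq k\}}\,\eta\leq Ck\quad\text{for all }k>0 .
\end{equation}

\textit{Step 2.} Let $\zeta\in C_0^\infty(\R^2\setminus\{0\})$ satisfy $0\leq\zeta\leq1$ and $\zeta(a,b)=1$ for $1/N\leq|a|+|b|\leq N$. Put $\psi=\zeta^2$ and $g=\log(1+P_\iota/\delta)$. Then
\[
0\leq g'\leq\delta^{-1},\qquad-g''\geq(g')^2-\delta^{-1}P_\iota'' .
\]
We apply \eqref{chain} to
\[
\Phi(u,v)=h\,g(z/h)\,\psi(u/h,v/h),
\]
and omit the arguments of $g$, $P_\iota$, $\zeta$ and $\psi$. Let $\Sigma$ be the set where $(u/h,v/h)\in\operatorname{supp}\zeta$. On $\Sigma$ we have $ch\leq|u|+|v|\leq Ch$ and $g\leq C\ell$. In particular, $0\leq\Phi\leq C\ell(|u|+|v|)$.

Since $\Phi_u=g'\psi+g\psi_a$ and $\Phi_v=-g'\psi+g\psi_b$, the chain rule takes the form
\[
\partial_t\Phi=\dv Y-h^{-1}g''\psi D-\mathcal E,\qquad|Y|\leq C\delta^{-1}S^{p-1},
\]
where
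\[
\mathcal E=g'F\cdot\nabla\psi+A(\nabla u)\cdot\nabla(g\psi_a)+A(\nabla v)\cdot\nabla(g\psi_b).
\]
We have $|\psi_a|+|\psi_b|\leq C\zeta$. By \eqref{vec}, both $|F|S$ and $S^{p-1}|\nabla z|$ are at most $CS^{p/2}D^{1/2}$. Therefore
\[
h|\mathcal E|\leq Cg'\zeta S^{p/2}D^{1/2}+C\ell S^p\chi_\Sigma\leq\tfrac12(g')^2\psi D+C\ell S^p\chi_\Sigma .
\]
It follows that
\[
\frac1{2h}(g')^2\psi D\leq\partial_t\Phi-\dv Y+\frac1{\delta h}P_\iota''(z/h)D+\frac{C\ell}hS^p\chi_\Sigma .
\]

\textit{Step 3.} Multiply by $\eta$ and integrate over $\Omega\times(s',s)$, where $s\leq T/2$. The first term on the right contributes at most $C\ell$, by the mass bound. So does the last one, by \eqref{level}. Since $h^{-1}P_\iota''(z/h)=P_{\iota h}''(z)$, we can use \eqref{approx} for the third. Let $\iota\to0$ and then $s'\to0$. Fatou's lemma and \eqref{vec} give
\[
h\int_0^s\!\!\int\psi\,S^{p-2}|\nabla G(z/h)|^2\,\eta\leq C\ell+\frac C\delta\Big(\kappa[u,v](K'\times(0,s))+\int_0^s\!\!\int_{K'}S^{p-1}\Big).
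\]
The expression in parentheses does not depend on $h$. It tends to zero with $s$, by Lemma \ref{lfin} and \eqref{flux}. We choose $s$ so that it is at most $\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{tR}}

\begin{proof}
\textit{Step 1.} Let $w\geq0$ be a solution in $\R^n\times(0,\infty)$ with $w\not\equiv0$. We claim that
\begin{equation}\label{spread}
t^{\frac1{p-2}}w(x,t)\to\infty\quad\text{as }t\to\infty,\text{ locally uniformly in }x .
\end{equation}
Suppose $w(x_0,t_0)>0$. For small $c$, the solution $b(x,t)=\mathcal B_c(x-x_0,t-t_0+1)$ lies below $w$ at time $t_0$. On bounded time intervals, $(b-w)^+$ is supported in a fixed ball. Take $\varphi\geq0$ in \eqref{id}, equal to $1$ on that ball. This gives $b\leq w$ for $t\geq t_0$. Since $n/\beta<1/(p-2)$, the claim follows.

By hypothesis and Lemma \ref{lKato}, both $u^+$ and $u^-$ are solutions. They cannot be positive at the same point, so \eqref{spread} shows that one of them vanishes identically. The same holds for $v$. If $u$ and $v$ have opposite signs, or if one of them is zero, they are ordered. Otherwise, after changing both signs if necessary, we may assume that $u,v\geq0$ and that neither is zero.

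\textit{Step 2.} Define
\[
U(x,\tau)=e^\tau u(x,e^{(p-2)\tau}),\qquad V(x,\tau)=e^\tau v(x,e^{(p-2)\tau}),\qquad\tau\in\R .
\]
Replacing $u$ by $u_\lambda$ replaces $U(x,\tau)$ by $U(x,\tau+\theta)$, where $\theta=\log\lambda$. By \eqref{spread}, both $U$ and $V$ tend to $\infty$ as $\tau\to\infty$, locally uniformly in $x$.

Fix $x$. By Lemma \ref{lsign}, the two closed sets
\[
I_+=\{\theta:U(x,\cdot+\theta)\geq V(x,\cdot)\},\qquad I_-=\{\theta:U(x,\cdot+\theta)\leq V(x,\cdot)\}
\]
cover $\R$. Large $\theta$ are not in $I_-$, because $U(x,\theta)>V(x,0)$. Large negative $\theta$ are not in $I_+$, because $U(x,0)<V(x,-\theta)$. So both sets are nonempty, and they meet because $\R$ is connected. Thus there is $\theta(x)$ with
\begin{equation}\label{shift}
U(x,\tau+\theta(x))=V(x,\tau)\quad\text{for all }\tau\in\R .
\end{equation}
This number is unique, since $U(x,\cdot)$ is not periodic.

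The identities $U(x,\theta(x))=V(x,0)$ and $V(x,-\theta(x))=U(x,0)$ show that $\theta$ is locally bounded. Any limit of $\theta(x_k)$ with $x_k\to x$ satisfies \eqref{shift}. By uniqueness, $\theta$ is continuous.

\textit{Step 3.} We show that $\theta$ is constant. Fix $x$, and choose $L>0$ with $V(x,L)>V(x,0)$. The function
\[
\Psi(y,\vartheta)=\int_0^L\big(U(y,\tau+\vartheta)-V(y,\tau)\big)\,d\tau
\]
is $C^1$, and $\Psi(y,\theta(y))=0$ for all $y$. At the point $(x,\theta(x))$ we have
\[
\partial_\vartheta\Psi=V(x,L)-V(x,0)>0,\qquad\nabla_y\Psi=0 .
\]
The second identity follows from \eqref{shift} and the first assertion of Lemma \ref{lsign}, applied to $u_\lambda$ and $v$ with $\lambda=e^{\theta(x)}$. Since $\theta$ is continuous, the implicit function theorem shows that it is differentiable at $x$ with $\nabla\theta(x)=0$. As $x$ was arbitrary, $\theta$ is a constant $\theta_0$.

If $\theta_0=0$, then $u=v$. Suppose that $\theta_0>0$. For each $x$, Lemma \ref{lsign} says that $U(x,\cdot)$ and $V(x,\cdot)=U(x,\cdot+\theta_0)$ are ordered. The inequality $U(x,\cdot+\theta_0)\leq U(x,\cdot)$ would make the sequence $U(x,k\theta_0)$, $k\geq1$, bounded. This is impossible, so $u\leq v$ everywhere. In the same way, $\theta_0<0$ gives $u\geq v$.
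\end{proof}

{\footnotesize REMARK}. {\em The assumption $\beta>0$ is used in the local bound {\rm (R1)}, in {\rm (R3)}, in the choice of scales \eqref{tj}, and in Case 2 of the proof of Theorem \ref{tC}. We make no claim for $1<p\leq\frac{2n}{n+1}$. The proof also relies on scaling and on the continuity of the gradient, so it does not cover operators with measurable coefficients.}

\end{document}
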